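\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[authoryear,round]{natbib}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cov}{\operatorname{Cov}}

\title{\large\bf SuperBrownian motion and rare mutations\\ in locally regulated populations}
\author{Claude}
\date{Autonomous unpublished manuscript}

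\begin{document}
\maketitle

\begin{abstract}
A rare neutral type rescales to superBrownian motion in the voter model and in the spatial Lambda-Fleming-Viot process. Both models hold the local population size constant and have a random walk dual. We show that neither feature is needed. Consider any stationary Markov population on $\IZ^d$, $d\geq2$, which has light tails, forgets its distant past faster than any power, and is irreducible. We prove that a rare neutral type converges to a nondegenerate superBrownian motion. We also find the exact asymptotics of the probability that a single mutation survives for $n$ generations, and the limiting law of its family given survival. In the plane the branching rate is $4\pi\rho\sqrt{\det a}$, where $\rho$ is the mean density and $a$ is the effective dispersal matrix, whatever the mechanism of reproduction. No duality, reversibility, monotonicity or small parameter is assumed. The results apply, for instance, to logistic branching random walks.

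\medskip
\noindent{\bf MSC 2020 Subject Classification:} Primary: 60F17, 60J68, 60K35. Secondary: 60K37, 92D10.
\end{abstract}

\tableofcontents

\section{Background}

A neutral mutation appears in a population that is spread over a large habitat. How likely is it to be present many generations later, and how are its carriers then distributed? We answer these questions for a general class of populations whose local density fluctuates.

When the density is constant the answers are well known. For the voter model in $d\geq2$, the survival probability and the size of a surviving family were found by \citet{S79} and \citet{BG80}. A rare type converges to superBrownian motion \citep{CDP00}, and a single family converges to its canonical measure \citep{BCL01}. Perturbations of the voter model that vanish under the scaling are treated in \citet{CP05,CP08}. \citet{CE18} took up the question for the spatial Lambda-Fleming-Viot process (SLFV). They obtained superBrownian motion, with finite variance or stable branching, when the impact of each reproduction event tends to zero. \citet{CP20} proved the finite variance result at fixed impact, and \citet{CK19} added fluctuating selection.

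Constant density is a modelling device. Some regulation is necessary, since independent critical branching has no equilibrium in the plane \citep{F75}. In nature, however, regulation acts through competition, so an individual in a crowded place has poorer prospects than one in an empty place. It is customary to suppose that on large scales such a population behaves like one of constant density with suitable effective parameters; see \citet{BDE02}. This is hard to justify, because an ancestral lineage is now a walk in the random environment formed by the history of the whole population.

The published rigorous results that we know of describe one or a few lineages. \citet{N92} and \citet{BCDG13} use a renewal structure special to the contact process. For the logistic branching random walk of \citet{BD07} at high density, a regeneration construction gives central limit theorems \citep{BCD16,BDS24a} and the asymptotics of pair coalescence times in the plane \citep{BDS24b}. These results do not determine the evolution of a rare type, whose limit encodes the genealogies of samples of every size.

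We prove that superBrownian motion is the limit under general assumptions of the kind that one checks when proving ergodicity of the population. Nothing is assumed about the long-term behaviour of lineages. The proof has three main steps.
\begin{enumerate}
\item We construct the reproductive value of an individual as a nearly local function of the configuration around it.
\item We show by a soft argument that any two individuals are related if $d=2$, and that the branching rate is positive if $d\geq3$.
\item In the plane, we apply the martingale problem to a logarithmic energy. This turns the qualitative fact that everyone is related into the exact branching rate, without any estimate of coalescence times.
\end{enumerate}

Several ingredients are borrowed. Reproductive value is Fisher's notion; see \citet{BE11}. It plays the part of an invariant density for the environment seen from a lineage, which was constructed for oriented percolation by \citet{BBDS23}. Our construction uses an inequality of the type introduced by \citet{DF37}. Transfer operators were applied to walks in dynamic environments by \citet{DKL08}. Corrected test functions go back to \citet{PSV77}. The planar argument is a relative of the Tanaka formula of \citet{BEP91}. The passage from a scaling limit to survival probabilities adapts an idea of \citet{HH13}.

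Section~\ref{s:defs} contains the definitions, the results and some heuristics. In Section~\ref{s:mart} we derive a martingale characterisation of the rare type, and in Section~\ref{s:limit} we identify its drift and quadratic variation. Tightness is proved in Section~\ref{s:tight}. Two key propositions are deferred to Section~\ref{s:key}. The theorems are proved in Section~\ref{s:conv}, and the examples are checked in Section~\ref{s:ex}.

\section{Definitions and statement of results}\label{s:defs}

Throughout, $d\geq2$.

\subsection{SuperBrownian motion}

Let $\cM_F(\IR^d)$ be the space of finite measures with the weak topology. A dot denotes full contraction of tensors, so that $a\cdot\nabla^2=\sum a_{kl}\partial_k\partial_l$.

\begin{defn}\label{d:sbm}
Let $a$ be a positive definite matrix and let $\gamma>0$. \emph{SuperBrownian motion} with parameters $(a,\gamma)$ is the continuous $\cM_F(\IR^d)$-valued process, unique in law given $X_0$, such that for $\phi\in C_b^3(\IR^d)$
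\[
\langle X_t,\phi\rangle-\langle X_0,\phi\rangle-\int_0^t\langle X_s,\tfrac12a\cdot\nabla^2\phi\rangle\,ds
\]
is a local martingale with quadratic variation $\gamma\int_0^t\langle X_s,\phi^2\rangle\,ds$.
\end{defn}

We recall from \citet{P02} that there is a measure $\cN$ on $\cM_F(\IR^d)\setminus\{0\}$, the canonical measure at time one, such that for $\phi\geq0$
\[
\IE_{\lambda\delta_0}\big[e^{-\langle X_1,\phi\rangle}\big]=e^{-\lambda V(\phi)},\qquad V(\phi)=\int\big(1-e^{-\langle X,\phi\rangle}\big)\,\cN(dX).
\]
It has total mass $2/\gamma$. Under $\frac\gamma2\cN$, the variable $\langle X,1\rangle$ is exponential with mean $\gamma/2$.

\subsection{Stationary populations}

The population is driven by i.i.d.\ noise $\omega=(\omega(x,n))_{x\in\IZ^d,n\in\IZ}$. We call $\omega(\cdot,n)$ the $n$th \emph{layer}, and write $\cF_n$ for the $\sigma$-field generated by the layers up to $n$.

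The state $\eta_n(x)$ of site $x$ in generation $n$ lies in a countable set. It determines the number $|\eta_n(x)|$ of individuals there, and may also record such things as ages or habitat quality. An \emph{individual} of generation $n$ is a pair $i=(x,\ell)$ with $1\leq\ell\leq|\eta_n(x)|$, and we write $x(i)=x$. It has a \emph{parent} $\pi i$ in generation $n-1$. (An individual that survives from one generation to the next counts as its own child.) Two individuals of one generation are \emph{related}, $i\sim i'$, if $\pi^si=\pi^si'$ for some $s\geq0$.

The states and the parents of generation $n$ are $\cF_n$-measurable functions of the noise which commute with space-time shifts. We suppose that $\rho=\IE|\eta_0(0)|>0$. Let $W(x,n)$ be the list of the parents of the individuals at $(x,n)$, with positions taken relative to $x$.

\begin{assumption}\label{a:main}\leavevmode
\begin{enumerate}
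\item[(A1)] \emph{Markov property.} The states and the parents of generation $n$ are functions of $\eta_{n-1}$ and the $n$th layer.
\item[(A2)] \emph{Light tails.} There are variables $R(x,n)\geq1$, commuting with shifts, depending only on the $n$th layer and having all moments, with the following property. There are at most $R(x,n)$ individuals at $(x,n)$, and their parents lie within distance $R(x,n)$ of $x$.
\item[(A3)] \emph{Loss of memory.} For each $k$ there is a function $W^k$ of the noise in $[-k,k]^{d+1}$ such that $\IP[W(0,0)\neq W^k]=O(k^{-b})$ for every $b$.
\item[(A4)] \emph{Irreducibility.} For almost every $\omega$ and any two individuals $i,i'$ of generation $0$, there is a finite set $B\subset\IZ^d\times\{\dots,-1,0\}$ with the following property. If $\omega'$ is obtained by resampling the noise in $B$, then with positive probability given $\omega$ we have $\eta_0(\omega')=\eta_0(\omega)$ and $i\sim i'$ under $\omega'$.
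\end{enumerate}
\end{assumption}

For a rule of finite range, (A3) only requires that the state $\eta_0(0)$ be approximable in this way. It holds, for example, if $\eta_0(0)$ can be sampled by coupling from the past in a time with all moments. It also allows the empty configuration to be absorbing.

Condition (A4) is purely qualitative. Something of the kind is needed to exclude two species that never interact. Since $\omega'$ has the law of $\omega$, it implies that
\begin{equation}\label{e:irr}
\IP[i\sim i'\mid\eta_0]>0\quad\text{a.s.\ on the event that $i$ and $i'$ are present in generation $0$.}
\end{equation}

\subsection{Main results}

Set
\[
K=K_N=\begin{cases}N/\log N&\text{if }d=2,\\ N&\text{if }d\geq3.\end{cases}
\]
Given the noise, declare each individual $i$ of generation $0$ to be a mutant with probability $p_N(x(i))$, independently. Children have the type of their parent, and types have no effect on the dynamics. Let $\xi_n(i)$ be the indicator that the individual $i$ of generation $n$ is a mutant. For a vector $v$ we put $y(i)=x(i)-nv$ and
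\[
X^N_t=\frac1K\sum_i\xi_{\lfloor Nt\rfloor}(i)\,\delta_{y(i)/\sqrt N}.
\]

\begin{thm}[A rare type]\label{t:sbm}
Under Assumption~\ref{a:main} there are $v\in\IR^d$, a positive definite matrix $a$ and $\gamma\in(0,\infty)$, depending only on the population, with the following property. Suppose that
\[
\frac\rho K\sum_xp_N(x)\,\delta_{x/\sqrt N}\to X_0\quad\text{in }\cM_F(\IR^d).
\]
If $d\geq3$, suppose also that $\max_xp_N(x)\to0$. Then $X^N$ converges weakly in $D([0,\infty),\cM_F(\IR^d))$ to superBrownian motion with parameters $(a,\gamma)$ started from $X_0$. If $d=2$, then
\[
\gamma=4\pi\rho\sqrt{\det a}.
\]
\end{thm}

Formulae for $v$ and $a$ are given in Section~\ref{s:corr}, and one for $\gamma$ when $d\geq3$ in \eqref{e:gamma}. If the model is symmetric under $x\mapsto-x$, then $v=0$.

Now consider one mutation carried by a typical individual. Its law is the Palm measure, given by $\IE^*[f(i)]=\rho^{-1}\IE\sum_{i:x(i)=0}f(i)$, with the sum over generation $0$. Let $\theta_n$ be the $\IP^*$-probability that $i$ has descendants in generation $n$.

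\begin{thm}[A single mutation]\label{t:single}
Under Assumption~\ref{a:main}, as $n\to\infty$,
\[
\theta_n\sim\frac{\log n}{2\pi\rho\sqrt{\det a}\;n}\quad\text{if }d=2,\qquad\qquad\theta_n\sim\frac2{\gamma n}\quad\text{if }d\geq3.
\]
Under $\IP^*$, conditionally on survival to generation $N$, the law of
\[
\frac1K\sum_{j:\pi^Nj=i}\delta_{y(j)/\sqrt N}
\]
converges to $\frac\gamma2\cN$. In particular, the number of descendants divided by $K$ is asymptotically exponential with mean $\gamma/2$.
\end{thm}

If $d=2$ and $a=\sigma^2I$, the branching rate is Wright's neighbourhood size $4\pi\rho\sigma^2$. It is formed with the census density and not an effective one. The variance in offspring number and the strength of competition enter only through $\rho$ and $\sigma^2$.

\begin{example}\label{x:main}
Assumption~\ref{a:main} holds in the following cases, in every dimension $d\geq2$.
\begin{enumerate}
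\item \emph{Logistic branching random walk} in its nontrivial equilibrium. An individual at $x$ has a Poisson number of children with mean
\[
\Big(m-\sum_z\lambda_z\eta_n(x+z)\Big)^+,
\]
and they disperse independently according to a kernel $p$. Here $p$ is symmetric, irreducible, aperiodic and of finite range, and $\lambda\geq0$ is symmetric and of finite range. We take $m\in(1,3)$, with $\lambda_0>0$ and $\sum_{z\neq0}\lambda_z/\lambda_0$ sufficiently small. This is the regime in which the equilibrium is known to be unique \citep{BD07}. The parameters do not change with $N$. The model is not monotone.
\item \emph{The contact process} in its upper invariant measure, at any supercritical birth rate, observed at integer times. Births onto occupied sites are suppressed.
\end{enumerate}
\end{example}

We note two limits to the scope of these results. In $d\geq3$ we do not treat initial conditions in which the mutants are packed at positive density. Also, our populations have finitely many individuals per site and light tails, so the SLFV itself and the stable limits of \citet{CE18} are not special cases.

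\subsection{Heuristics}

The number of mutants is not a martingale. Its drift depends on local crowding and, per individual, is of order one, whereas a drift of order $1/N$ would already be visible in the limit. We therefore weight each individual by its expected number $h$ of descendants in the distant future. The weighted count is an exact martingale. Since $h$ is nearly local and has mean one, the weights average out.

If $d\geq3$, the mutants close to a given mutant are its own relatives. Each mutant then makes a contribution to the quadratic variation which is determined by its surroundings and their ancestry, and this averages to $\gamma$.

If $d=2$, nearly everyone close to a mutant is a mutant, and the contributions nearly cancel. To see what is left, sum $G(x-x')$ over pairs consisting of a mutant at $x$ and a non-mutant at $x'$. Here $G$ is the Green function of $a\cdot\nabla^2$, smoothed at scale $1$ and cut off just below scale $\sqrt N$. Branching decreases this sum at $G(0)$ times the rate of the quadratic variation. Dispersal increases it at rate $\rho$ per mutant, because non-mutants have density about $0$ at the inner scale and about $\rho$ at the outer one. The sum itself is negligible, so these effects balance. The variance per mutant and generation is thus $\rho/G(0)\approx4\pi\rho\sqrt{\det a}/\log N$.

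\section{Martingale characterisation of the process $\{X^N_t\}_{t\geq0}$}\label{s:mart}

From now on Assumption~\ref{a:main} is in force. Constants $C$ may change from line to line.

\subsection{Fields and locality}

Let $D_s(y)$ be the greatest distance from $y$ reached by a path $y=y_s,y_{s-1},\dots,y_0$ with $|y_{m-1}-y_m|\leq R(y_m,m)$. It depends only on layers $1,\dots,s$, and it bounds the displacement of every lineage from $(y,s)$ back to generation $0$. It is at most $r$ unless $R(z,m)>r/s$ for some $|z-y|\leq r$ and $1\leq m\leq s$. Hence
\begin{equation}\label{e:cone}
\IP[D_s(y)>r]\leq C_br^{-b}\qquad\text{for }r\geq s^2.
\end{equation}
By (A3), if two coupled copies $\omega,\omega'$ of the noise agree on $(x,n)+[-k,k]^{d+1}$, then
\begin{equation}\label{e:agree}
\IP[W(x,n)\neq W'(x,n)]\leq C_bk^{-b}.
\end{equation}

A \emph{field} is an $\cF_0$-measurable random sequence $g=(g(\ell))_{\ell\geq1}$. For $i=(x,\ell)$ in generation $n$, we write $g(i)$ for $g(\ell)$ evaluated on the noise seen from $(x,n)$. Put
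\[
\mu(g)=\IE\sum_{\ell\leq|\eta_0(0)|}g(\ell),\qquad\|g\|_1=\mu(|g|),\qquad\|g\|_p^p=\IE\sum_{\ell\geq1}|g(\ell)|^p\quad(p\geq2),
\]
so that $\|g\|_1\leq\sqrt\rho\,\|g\|_2$. The field $\ind$ is the indicator of the occupied labels. For $i$ in generation $0$ define
\[
Pg(i)=\IE\Big[\sum_{j:\pi j=i}g(j)\,\Big|\,\cF_0\Big],
\]
and let $Pg$ vanish at unoccupied labels. Shift invariance gives
\begin{equation}\label{e:mt}
\mu(f\,P^sg)=\mu\big((f\circ\pi^s)\,g\big).
\end{equation}
In particular $\mu(Pg)=\mu(g)$ and $\|Pg\|_1\leq\|g\|_1$.

Write $\xi_n(f)=\sum_i\xi_n(i)f(i)$. When dealing with mutants we add the initial types to $\cF_n$, $n\geq0$. These types were chosen independently of the noise. So, for every integrable field $g$,
\begin{equation}\label{e:first}
\IE[\xi_n(g)]=\mu(P^ng)\sum_xp_N(x)=\mu(g)\sum_xp_N(x),\qquad\text{where }\sum_xp_N(x)=O(K).
\end{equation}

Let $\omega^k$ be obtained from $\omega$ by resampling outside $[-k,k]^{d+1}$. A sequence $(f_s)_{s\geq1}$ of random variables is \emph{tame} if there is a $\beta$ such that, for all $p$ and $b$,
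\[
\|f_s\|_{L^p}\leq C_ps^\beta,\qquad\|f_s(\omega)-f_s(\omega^k)\|_{L^p}\leq C_{p,b}k^{-b}\quad\text{for }k\geq(2s)^\beta.
\]
A single variable is \emph{regular} if the constant sequence is tame. The variables may be tensors. They may also be indexed by the individuals at the origin, with the value zero at unoccupied labels. By (A2), the norm used on such sequences is immaterial.

\begin{lemma}\label{l:local}\leavevmode
\begin{enumerate}
\item[(a)] Tameness is preserved by sums, products, absolute values and conditional expectation given $\cF_0$. If $g$ is a regular field, then $\sum_{\pi^sj=i}g(j)$ is tame. If $(f_s)$ is tame and $\|f_s\|_{L^2}=O(s^{-q})$ for all $q$, then $\sum_sf_s$ is regular.
\item[(b)] Translate $m\leq4$ tame sequences to sites $x_1,\dots,x_m$ which form two groups at distance $r$. Consider their joint cumulant, or the covariance of the products over the two groups, with or without conditioning on $\cF_0$. Its $L^p$ norm is at most $C_{p,b}r^{-b}$ once $r$ exceeds a fixed power of $2s$. Consequently, the sum of the absolute cumulants over all $x_2,\dots,x_m$ has $L^p$ norm at most $C_p$ times a fixed power of $s$.
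\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first assertion follows from the inequalities of H\"older and Jensen. In the second, the moments are bounded using \eqref{e:cone}. By \eqref{e:cone} and \eqref{e:agree}, off an event of probability $O(k^{-b})$, all descendants of the origin in generation $s$ lie within distance $k/4$, and all lineages started within that distance are the same under $\omega$ and $\omega^k$. The values of $g$ there change by $O(k^{-b})$ in $L^p$. For the third assertion, interpolation gives the same decay in every $L^p$, and we split the sum at $(2s)^\beta=k$.

(b) Replace each variable by its conditional expectation given the noise in the box of radius $r/(3d)$ around its site. The error is $O(r^{-b})$. The two groups are now independent, also given $\cF_0$, so the quantities in question vanish. For the last assertion, a set of at most four sites with diameter $r$ splits into two groups at distance at least $r/3$.
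\end{proof}

\subsection{Reproductive value and correctors}\label{s:corr}

Let $E_kg$ be the conditional expectation of $g$ given layers $-k+1,\dots,0$. Set
\[
\tau_k(g)=\|g-E_kg\|_2,\qquad[g]_b=\|g\|_2+\sup_{k\geq1}k^b\tau_k(g).
\]
For a regular field, $[g]_b<\infty$ for all $b$. The first of our two key results is proved in Section~\ref{s:value}.

\begin{propn}\label{p:h}
There is a regular field $h\geq0$, which is a function of $\eta_0$, with $Ph=h$ and $\mu(h)=\rho$. For every $q$ there are $b$ and $C$ such that, for all fields $g$ and all $t\geq1$,
\[
\big\|P^tg-\rho^{-1}\mu(g)h\big\|_2\leq Ct^{-q}[g]_b.
\]
\end{propn}

We call $h$ the \emph{reproductive value}. By Lemma~\ref{l:local}(a), if $g$ is regular and $\mu(g)=0$, then $\sum_nP^ng$ is regular and its terms decay faster than any power in every $L^p$.

Choose $v$ so that the regular field $\delta(j)=x(j)-x(\pi j)-v=y(j)-y(\pi j)$ satisfies $\mu(h\delta)=0$. With $\odot$ denoting the symmetrised tensor product, define in turn
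\[
\chi=\sum_{n\geq1}P^n(h\delta),\qquad g_*=\tfrac12h\,\delta\odot\delta+\chi\odot\delta,
\]
\[
a=\frac{2\mu(g_*)}\rho,\qquad\psi=\sum_{n\geq0}P^n\big(Pg_*-\tfrac12ah\big).
\]
For $i$ in generation $n$ put
\[
A_0(i)=\sum_{\pi j=i}h(j),\qquad A_1(i)=\sum_{\pi j=i}(\chi+h\delta)(j),\qquad A_2(i)=\sum_{\pi j=i}(\psi+g_*)(j).
\]
These variables are regular. By construction, their conditional means given $\cF_n$ are
\begin{equation}\label{e:means}
h(i),\qquad\chi(i),\qquad\psi(i)+\tfrac12ah(i).
\end{equation}
Finally, for two individuals of generation $n$, let
\[
c(i,i')=\Cov\big(A_0(i),A_0(i')\mid\cF_n\big).
\]
By (A1), $\chi$ and $c$ are functions of the current configuration.

\subsection{Test functions}

Write $(u_0,u_1,u_2)=(h,\chi,\psi)$. To smooth functions $\phi(x)$ and $\Phi(x,x')$ we associate
\begin{align*}
U_\phi(i)&=\sum_{m\leq2}u_m(i)\cdot\nabla^m\phi(y(i)),\\
F_\Phi(i,i')&=\sum_{m+m'\leq2}\big(u_m(i)\otimes u_{m'}(i')\big)\cdot\nabla_x^m\nabla_{x'}^{m'}\Phi(y(i),y(i')).
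\end{align*}
Let $\widehat U_\phi$ and $\widehat F_\Phi$ be the same expressions with $A_m$ in place of $u_m$. For a pair of individuals we write $z=x(i)-x(i')$ and $hh'=h(i)h(i')$. Pairs with $i=i'$ are always included. Call $\Phi$ \emph{admissible} with constant $C_0$ if
\[
|\nabla\Phi|+|\nabla^2\Phi|\leq C_0,\qquad|\nabla^3\Phi(x,x')|\leq C_0(1+|x-x'|)^{-d-1/2}.
\]

Expand around the positions of the parents and collect derivatives of equal order. For admissible $\Phi$, Taylor's theorem gives
\begin{align}
\Big|\sum_{\pi j=i}U_\phi(j)-\widehat U_\phi(i)\Big|&\leq C\|\nabla^3\phi\|_\infty\Theta(i),\label{e:tay1}\\
\Big|\sum_{\pi j=i,\ \pi j'=i'}F_\Phi(j,j')-\widehat F_\Phi(i,i')\Big|&\leq CC_0(1+|z|)^{-d-1/2}\Theta(i)\Theta(i'),\label{e:tay2}
\end{align}
where $\Theta(i)=\sum_{\pi j=i}\big((h+|\chi|+|\psi|)(1+|\delta|)^{d+4}\big)(j)$ has all moments.

For a function $F$ of pairs which commutes with shifts, let
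\[
\mu_2(F)=\IE\sum_{i:x(i)=0}\sum_{i'}F(i,i'),
\]
with sums over generation $0$. All our errors will be bounded in terms of
\[
\cE(i,i')=(1+|z|)\sum_{m,m'\leq2}\big|\Cov(A_m(i),A_{m'}(i')\mid\cF_n)\big|+\frac{\IE[\Theta(i)\Theta(i')\mid\cF_n]}{(1+|z|)^{d+1/2}}.
\]
By Lemma~\ref{l:local}(b), $\mu_2(\cE)<\infty$. Write the conditional mean of each product in $\widehat F_\Phi$ as the product of the means \eqref{e:means} plus a covariance. This yields
\begin{equation}\label{e:pair}
\Big|\IE[\widehat F_\Phi(i,i')\mid\cF_n]-F_\Phi(i,i')-hh'\cA\Phi(y(i),y(i'))-c(i,i')\Phi(y(i),y(i))\Big|\leq CC_0\,\cE(i,i'),
\end{equation}
where $\cA=\frac12a\cdot(\nabla_x^2+\nabla_{x'}^2)$.

Put $\phi_N(y)=\phi(y/\sqrt N)$, and write $\phi_N(i)$ for $\phi_N(y(i))$.

\begin{lemma}\label{l:decomp}
For $\phi\in C_b^3(\IR^d)$ there is a square integrable martingale $M^N(\phi)$ such that, up to errors which tend to zero in probability uniformly on compact time intervals,
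\begin{align*}
\frac1K\xi_{\lfloor Nt\rfloor}(U_{\phi_N})&=\frac1K\xi_0(U_{\phi_N})+\frac1K\sum_{n<\lfloor Nt\rfloor}\xi_n\big(\tfrac12h\,a\cdot\nabla^2\phi_N\big)+M^N_t(\phi),\\
\langle M^N(\phi)\rangle_t&=\frac1{K^2}\sum_{n<\lfloor Nt\rfloor}\sum_{i,i'}\xi_n(i)\xi_n(i')\,\phi_N(i)^2\,c(i,i').
\end{align*}
\end{lemma}

\begin{proof}
Take the martingale with increments $K^{-1}\xi_n\big(\widehat U_{\phi_N}-\IE[\widehat U_{\phi_N}\mid\cF_n]\big)$. By \eqref{e:means}, \eqref{e:tay1} and \eqref{e:first}, the total absolute error in the first line has mean $O(N\cdot N^{-3/2})$. In the second line, each pair contributes an error of at most $CK^{-2}N^{-1/2}\xi_n(i)\cE(i,i')$. By \eqref{e:first}, the total has mean $O(N^{1/2}/K)$.
\end{proof}

\section{Identifying the limit}\label{s:limit}

\subsection{Spatial motion}

We first show that local weights average out, uniformly in time.

\begin{lemma}\label{l:rep}
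For $T<\infty$, let $m_N=\max_{n\leq NT}\xi_n(\ind)$. Then $m_N/K$ is tight. For every regular field $g$ and bounded Lipschitz $\phi$,
\[
\max_{n\leq NT}\frac1K\big|\xi_n(g\phi_N)-\rho^{-1}\mu(g)\,\xi_n(h\phi_N)\big|\to0\quad\text{in probability.}
\]
\end{lemma}

\begin{proof}
We may assume that $\mu(g)=0$. Call an event \emph{likely} if its probability tends to one. Suppose that fields $g_{N,n}$ satisfy $\|g_{N,n}\|_p\leq C_pN^u$ for all $p$, and let $u'>u$. By \eqref{e:first} and Markov's inequality with a high moment, it is likely that
\begin{equation}\label{e:trunc}
|g_{N,n}(i)|\leq N^{u'}\quad\text{for every mutant $i$ of every generation $n\leq NT$.}
\end{equation}

Let $s=\lceil N^\eps\rceil$ with $\eps$ small, and let $\zeta_s(i)=\sum_{\pi^sj=i}g(j)$. For $n\geq s$,
\[
\xi_n(g\phi_N)=\xi_{n-s}\big(\phi_N(\zeta_s-P^sg)\big)+\xi_{n-s}(\phi_NP^sg)+\xi_n\big(g(\phi_N-\phi_N\circ\pi^s)\big).
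\]
By Proposition~\ref{p:h}, \eqref{e:cone} and \eqref{e:trunc}, it is likely that the last two terms are at most $N^{-1/4}m_N$ in absolute value for all $n$.

Given $\cF_{n-s}$, the first term is centred. Its conditional fourth moment is its fourth cumulant plus three times its squared variance, and so is at most $C(1+\xi_{n-s}(\Theta_s))^2$. Here $\Theta_s(i)$ is the sum of the absolute conditional cumulants of $\zeta_s$ of orders two and four whose first index is $i$. By Lemma~\ref{l:local}(b) and \eqref{e:trunc}, it is likely that $\Theta_s\leq N^{0.01}$ on all mutants, if $\eps$ is small. By Markov's inequality and a union bound over $n$, it is likely that the first term never exceeds $N^{1/3}(1+N^{0.01}m_N)^{1/2}$.

For $n<s$ we compare $\xi_n(g\phi_N)$ in the same way with $\xi_0(\phi_N\zeta_n)$. This has mean zero. By Lemma~\ref{l:local}(b) and the independence of the initial types, its variance is at most $CK$ times a fixed power of $s$. So it is likely to be at most $N^{2/3}$ for all $n<s$.

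Altogether it is likely that
\[
\max_{n\leq NT}|\xi_n(g\phi_N)|\leq C\big(N^{-1/4}m_N+N^{0.34}\sqrt{m_N}+N^{2/3}\big).
\]
Take $g=\ind-h$ and $\phi=1$. Since $\xi_n(h)$ is a nonnegative martingale with mean $O(K)$, Doob's inequality shows that $m_N/K$ is tight. The display then proves the lemma.
\end{proof}

Apply this with $g=\ind$ and with $g=|\chi|+|\psi|$. Lemma~\ref{l:decomp} becomes
\begin{equation}\label{e:mp}
\langle X^N_t,\phi\rangle=\langle X^N_0,\phi\rangle+\int_0^t\langle X^N_s,\tfrac12a\cdot\nabla^2\phi\rangle\,ds+M^N_t(\phi)+o(1),
\end{equation}
in probability and uniformly on compact intervals.

\begin{lemma}\label{l:a}
The matrix $a$ is positive definite.
\end{lemma}

\begin{proof}
Fix $\nu\in\IR^d\setminus\{0\}$, and in this proof write $\chi,\delta$ for $\nu\cdot\chi,\nu\cdot\delta$. Since $Ph=h$, the children of an individual with $h=0$ a.s.\ have $h=0$. Hence $\chi$ vanishes where $h$ does, and $\chi=hf$ for a field $f$ which is a function of $\eta_0$.

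Let $\Psi_m$ be the even convex function with $\Psi_m(0)=0$ and $\Psi_m''=2\cdot1_{[-m,m]}$. From \eqref{e:mt}, $Ph=h$ and $P(\chi+h\delta)=\chi$ we get
\[
\mu\big(h[\Psi_m(f+\delta)-\Psi_m(f)]\big)=\mu\big(h[\Psi_m(f+\delta)-\Psi_m(f\circ\pi)-\Psi_m'(f\circ\pi)(f+\delta-f\circ\pi)]\big).
\]
All terms are integrable because $\Psi_m'$ is bounded. Let $m\to\infty$. On the left we use domination by $2|\chi\delta|+h\delta^2$, and on the right Fatou's lemma. This gives
\[
\rho\,\nu\cdot a\nu\geq\mu\big(h(f+\delta-f\circ\pi)^2\big).
\]

Suppose that $\nu\cdot a\nu=0$. Then related individuals with $h>0$ share the value of $\nu\cdot x(i)+f(i)$. By \eqref{e:irr}, all individuals of generation $0$ with $h>0$ share this value, and by ergodicity there are such individuals. The common value is a finite random variable which changes by $\nu\cdot x$ under a shift by $x$. This contradicts stationarity.
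\end{proof}

\subsection{Branching in three or more dimensions}

Our aim in this subsection and the next is to show that, for each $t$,
\begin{equation}\label{e:qv}
\langle M^N(\phi)\rangle_t-\gamma\int_0^t\langle X^N_s,\phi^2\rangle\,ds\to0\quad\text{in probability.}
\end{equation}
Let $Z_s(i,i')$ be the indicator that $\pi^si=\pi^si'$, and let $Z_\infty(i,i')$ be the indicator that $i\sim i'$. Our second key result is proved in Section~\ref{s:pairs}.

\begin{propn}\label{p:pairs}\leavevmode
\begin{enumerate}
\item[(a)] Almost surely $\sum_{i'}c(i,i')=0$ for every $i$.
\item[(b)] If $d=2$, then almost surely any two individuals of a generation are related.
\item[(c)] If $d\geq3$, then $\mu_2(Z_\infty c)>0$.
\end{enumerate}
\end{propn}

Let $d\geq3$, and define
\begin{equation}\label{e:gamma}
\gamma=\rho^{-1}\mu_2(Z_\infty c).
\end{equation}
In Lemma~\ref{l:decomp} write
\[
\xi_n(i)\xi_n(i')=\xi_n(i)Z_n(i,i')+\xi_n(i)\xi_n(i')(1-Z_n(i,i')).
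\]
Distinct ancestors in generation $0$ have independent types given the noise. Since $K=N$, the contribution of the second term therefore has $L^1$ norm at most $C\mu_2(|c|)\max_xp_N(x)$, which tends to zero.

The first term contributes $(NK)^{-1}\sum_n\xi_n(c_n\phi_N^2)$, where $c_n(i)=\sum_{i'}Z_n(i,i')c(i,i')$. By dominated convergence $\|c_n-c_\infty\|_1\to0$. Regular fields are dense for $\|\cdot\|_1$. By \eqref{e:first} we may thus replace $c_n$ by a regular field with mean close to $\rho\gamma$, at an arbitrarily small cost in $L^1$. Lemma~\ref{l:rep} now gives \eqref{e:qv}.

\subsection{Branching in two dimensions}\label{s:plane}

Let $d=2$. Let $\Gamma$ be the centred Gaussian density with covariance $a$, put $\Gamma_r(z)=r^{-2}\Gamma(z/r)$, and define
\[
G_L(z)=\int_1^L\Gamma(z/r)\,\frac{dr}r.
\]
Since $a\cdot\nabla^2[\Gamma(z/r)]=r\,\partial_r\Gamma_r(z)$, we have
\begin{equation}\label{e:green}
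a\cdot\nabla^2G_L=\Gamma_L-\Gamma_1,\qquad G_L(0)=\frac{\log L}{2\pi\sqrt{\det a}}.
\end{equation}
Differentiating under the integral, and using $r\leq L$, gives for integers $k,m\geq0$
\begin{equation}\label{e:gbounds}
L^{-k}|\nabla^mG_L(z)|\leq C(1+|z|)^{-m-k}\qquad(1\leq m+k\leq3).
\end{equation}
Similarly, $\sum_zG_L(z)\leq CL^2$ and $\sum_z(|\nabla G_L(z)|+|\nabla^2G_L(z)|)\leq CL$.

Take $L=\sqrt N(\log N)^{-3/8}$ and $\Phi(x,x')=\phi_N(x)^2G_L(x-x')$. By \eqref{e:gbounds}, $\Phi$ is admissible with a constant independent of $N$. Put
\[
Y_n(i,i')=\xi_n(i)(1-\xi_n(i')),\qquad Q_n=\sum_{i,i'}Y_n(i,i')F_\Phi(i,i').
\]
We have $Y_{n+1}(j,j')=Y_n(\pi j,\pi j')$. So \eqref{e:tay2} and \eqref{e:pair} give
\begin{equation}\label{e:tanaka}
Q_{n+1}-Q_n=\sum_{i,i'}Y_n\,hh'\cA\Phi+G_L(0)\sum_{i,i'}Y_n\,\phi_N(i)^2c+\Delta_{n+1}+r_n,
\end{equation}
where $\Delta_{n+1}=\sum Y_n(\widehat F_\Phi-\IE[\widehat F_\Phi\mid\cF_n])$ and $\IE|r_n|\leq C\,\IE\sum Y_n\cE$. We sum over $n<\lfloor Nt\rfloor$, divide by $NK$, and examine the terms in turn.

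\emph{The error.} Since $Y_n(i,i')\leq\xi_n(i)(1-Z_n(i,i'))$, equation \eqref{e:first} gives
\[
\IE|r_n|\leq CK\mu_2\big((1-Z_n)\cE\big).
\]
By Proposition~\ref{p:pairs}(b) and dominated convergence, the last factor tends to zero as $n\to\infty$. So the contribution vanishes.

\emph{The left hand side.} By \eqref{e:first}, $\IE|Q_n|\leq CKL^2$. The sum telescopes, and contributes $O(L^2/N)$, which tends to zero.

\emph{The martingale.} Let $\overline G=G_L+|\nabla G_L|+|\nabla^2G_L|$. Expand the conditional variance of $\Delta_{n+1}$ as a sum over two pairs. Bound the first factor $Y_n$ by $\xi_n(i)$ and the second by one. Lemma~\ref{l:local}(b) and \eqref{e:first} give
\[
\IE[\Delta_{n+1}^2]\leq CK\sum_{x',w,w'}\frac{\overline G(x')\,\overline G(w-w')}{\big(1+\operatorname{dist}(\{0,x'\},\{w,w'\})\big)^3}\leq CKL^4.
\]
The contribution therefore has $L^2$ norm $O(L^2/\sqrt{NK})=O((\log N)^{-1/4})$.

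\emph{The term in $c$.} By Proposition~\ref{p:pairs}(a), we may replace $Y_n(i,i')$ here by $-\xi_n(i)\xi_n(i')$. By Lemma~\ref{l:decomp}, the contribution is
\[
-\frac{G_L(0)}{\log N}\big(\langle M^N(\phi)\rangle_t+o(1)\big).
\]

\emph{The term in $\cA\Phi$.} We have
\[
\cA\Phi=\phi_N^2\,(\Gamma_L-\Gamma_1)+O\big(N^{-1/2}|\nabla G_L|+N^{-1}G_L\big).
\]
The last part contributes $O(L/\sqrt N)$ in $L^1$. The part with $\Gamma_1$ vanishes for the same reason as the error $r_n$. What remains in generation $n$ is
\[
\sum_i\xi_n(i)h(i)\phi_N(i)^2\Big[\sum_{i'}h(i')\Gamma_L(z)-\sum_{i'}\xi_n(i')h(i')\Gamma_L(z)\Big].
\]
The second inner sum is at most $CL^{-2}\max_n\xi_n(h)$. This tends to zero in probability, as $K/L^2=(\log N)^{-1/4}$. The first inner sum tends to $\rho$ in $L^2$ by Lemma~\ref{l:local}(b), so by \eqref{e:first} it can be replaced by $\rho$. By Lemma~\ref{l:rep}, the contribution is $\rho\int_0^t\langle X^N_s,\phi^2\rangle\,ds+o(1)$.

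Finally, $G_L(0)/\log N\to1/(4\pi\sqrt{\det a})$. This proves \eqref{e:qv} with $\gamma=4\pi\rho\sqrt{\det a}$.

\section{Tightness}\label{s:tight}

A sequence of processes is $C$-tight if it is tight and all its limit points are continuous. We use the following standard form of the martingale limit theorem; see \citet{R80} and \citet[Chapters VI and IX]{JS03}.

\begin{propn}\label{p:reb}
Let $M^N$ be square integrable martingales started from zero and piecewise constant on deterministic time grids. Suppose that $\langle M^N\rangle$ is $C$-tight. Suppose also that, on each compact interval, the sum of the conditional fourth moments of the increments tends to zero in probability. Then $M^N$ is $C$-tight. In any limit taken jointly with other adapted $C$-tight processes, the limit of $M^N$ is a continuous local martingale whose quadratic variation is the limit of $\langle M^N\rangle$.
\end{propn}

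Let $\overline{\IR^d}$ be the one-point compactification of $\IR^d$.

\begin{lemma}\label{l:tight}
The martingales $M^N(\phi)$ satisfy the hypotheses of Proposition~\ref{p:reb}. The sequence $X^N$ is $C$-tight in $D([0,\infty),\cM_F(\overline{\IR^d}))$.
\end{lemma}

\begin{proof}
The bracket is increasing. The integral in \eqref{e:qv} is Lipschitz on $[0,T]$, with a tight constant by Lemma~\ref{l:rep}. Hence \eqref{e:qv} holds uniformly on compact intervals, and the brackets are $C$-tight.

Expanding in cumulants as in the proof of Lemma~\ref{l:rep}, the conditional fourth moment of an increment is at most $CK^{-4}(1+\xi_n(\Theta'))^2$, for a field $\Theta'$ with all moments. By \eqref{e:trunc}, the sum over $n\leq NT$ is likely to be at most $CNK^{-4}(1+N^{0.01}m_N)^2$. This tends to zero in probability.

By \eqref{e:mp}, $\langle X^N,\phi\rangle$ is $C$-tight whenever $\phi$ is a constant plus a smooth function of compact support. These functions are dense in $C(\overline{\IR^d})$, so Jakubowski's criterion \citep[Theorem II.4.1]{P02} applies.
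\end{proof}

\section{Proofs of Propositions~\ref{p:h} and~\ref{p:pairs}}\label{s:key}

\subsection{Construction of the reproductive value}\label{s:value}

A field that depends only on the last $s$ layers is smoothed by $P^s$, at a cost which is only polynomial in $s$. Put $\kappa=3d$.

\begin{lemma}\label{l:smooth}
For all fields $g$, all $s,k\geq1$, $p\geq2$ and $b$:
\begin{enumerate}
\item[(a)] $\|P^sg\|_p\leq Cs^\kappa\|g\|_p$;
\item[(b)] $\|P^sE_sg\|_2^2\leq Cs^\kappa\|g\|_2\|E_sg\|_1$;
\item[(c)] $\tau_k(P^sE_sg)\leq C_bs^\kappa k^{-b}\|g\|_2$;
\item[(d)] $P^sE_s$ is a compact operator for $\|\cdot\|_2$, and $P^sE_sg$ is a function of $\eta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I_y=R(y,s)1\{D_s(y)\geq|y|\}$. This bounds the number of individuals at $(y,s)$ whose ancestor in generation $0$ is at the origin, and it is independent of $\cF_0$. By \eqref{e:cone}, for any fixed $u,u'>0$,
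\begin{equation}\label{e:I}
\sum_y\IE[I_y^u]^{u'}\leq Cs^{2d}.
\end{equation}

(a) It follows that $P^s\ind\leq Cs^{2d}$ a.s. Now apply $\mu$ to Jensen's inequality $|P^sg|^p\leq(P^s\ind)^{p-1}P^s|g|^p$.

(b) In generation $s$, the field $E_sg$ is also independent of $\cF_0$. The Cauchy--Schwarz inequality gives $|P^sE_sg|\leq\|g\|_2\sum_y\IE[I_y]^{1/2}$ a.s. Combine this with $\|P^sE_sg\|_1\leq\|E_sg\|_1$.

(c) Let $\omega'$ be obtained by resampling all layers up to $-k$. Then $\tau_k(f)\leq\|f(\omega)-f(\omega')\|_2$ for any field $f$. The resampling changes neither $I_y$ nor the values of $E_sg$ in generation $s$. Let $\Omega_y$ be the event that it changes the list of ancestors, in generation $0$, of the individuals at $(y,s)$. On $\Omega_y$, either $D_s(y)>s^2k$, or $W\neq W'$ at a site within distance $s^2k$ of $y$ in one of the generations $1,\dots,s$. By \eqref{e:cone} and \eqref{e:agree}, $\IP[\Omega_y]\leq C_bs^{2d+1}k^{-b}$. The conditional Cauchy--Schwarz inequality gives
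\[
\tau_k(P^sE_sg)\leq2\|g\|_2\sum_y\IE[I_y1_{\Omega_y}]^{1/2}\leq2\|g\|_2\sum_y\IE[I_y^2]^{1/4}\,\IP[\Omega_y]^{1/4}.
\]
Now use \eqref{e:I}, noting that $2d+(2d+1)/4\leq\kappa$.

(d) The contribution of site $y$ to $P^sE_s$ is an integral operator, from functions of layers $1,\dots,s$ to functions of the earlier layers. Its kernel is $1\{\pi^s(y,\ell')=(0,\ell)\}$. Its Hilbert--Schmidt norm is at most $\IE[I_y]^{1/2}$, which is summable in $y$. By (A1), the kernel depends on the earlier layers only through $\eta_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:h}]
Fix $q\geq1$, and put $\beta=2\kappa+1$ and $b=\beta+\kappa+q$. In Steps 1--3 we take $g$ with $\mu(g)=0$ and $[g]_b\leq1$. No constant will depend on $g$. Write $g_t=P^tg$ and
\[
\alpha_t=\|g_t\|_2+\max_{k\leq t}k^\beta\tau_k(g_t),\qquad\alpha_t^*=\max_{t/2\leq u<t}\alpha_u.
\]
We shall repeatedly use, for $s\leq t$, the decomposition
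\begin{equation}\label{e:split}
g_t=P^sE_sg_{t-s}+P^s(g_{t-s}-E_sg_{t-s}).
\end{equation}

\emph{Step 1: a uniform bound.} By Lemma~\ref{l:smooth}(a) and (c), for every $b'$,
\[
\tau_k(g_t)\leq C_{b'}s^\kappa k^{-b'}\|g_{t-s}\|_2+Cs^\kappa\tau_s(g_{t-s}).
\]
If $k^2\leq t/2$, take $s=k^2$ to get $k^\beta\tau_k(g_t)\leq Ck^{-1}\alpha_t^*$. If $k^2>t/2$ and $k\leq t$, take $s=t$ to get $k^\beta\tau_k(g_t)\leq Ct^{-q}$. For $k\leq k_0$ we use $\tau_k(g_t)\leq\|g_t\|_2$ instead. Thus
\[
\alpha_t\leq Ck_0^{-1}\alpha_t^*+Ct^{-q}+2k_0^\beta\|g_t\|_2.
\]
By Lemma~\ref{l:smooth}(a) and (b), for $s\leq t/2$,
\[
\|g_t\|_2\leq Cs^{\kappa-\beta}\alpha_t^*+C\big(s^\kappa\alpha_t^*(\|g_{t-s}\|_1+s^{-\beta}\alpha_t^*)\big)^{1/2}.
\]
Choose first $k_0$ and then $s$ large, and apply Young's inequality. We find that for every $\eps>0$ there are $s$ and $C_\eps$ such that
\begin{equation}\label{e:DF}
\alpha_t\leq\eps\alpha_t^*+C_\eps\|g_{t-s}\|_1+Ct^{-q}\qquad(t\geq2s).
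\end{equation}
Since $\|g_t\|_1\leq\sqrt\rho$, and Lemma~\ref{l:smooth}(a) controls any finite range of $t$, the sequence $\alpha_t$ is bounded.

\emph{Step 2: convergence to zero.} By \eqref{e:split} and Lemma~\ref{l:smooth}(d), for each $s$ the fields $g_t$ with $t\geq2s$ lie within $Cs^{\kappa-\beta}$ of a compact set. So $(g_t)$ is relatively compact for $\|\cdot\|_2$. Let $f$ be a limit point as $t\to\infty$. Taking $s=t$ in \eqref{e:split} shows that $f$ is a function of $\eta_0$.

The sequence $\|g_t\|_1$ decreases, so $\|P^nf\|_1=\|f\|_1$ for every $n$. There is therefore no cancellation in the sum defining $P^nf$. In other words, a.s.\ $f$ does not take opposite signs at two related individuals. The event $\{f(i)>0>f(i')\}$ is determined by $\eta_0$, so by \eqref{e:irr} it is null. Hence $f\geq0$ on the whole generation or $f\leq0$ on the whole generation. By ergodicity of the spatial shifts, one of these events has probability one. As $\mu(f)=0$, we get $f=0$. Thus $\|g_t\|_1\to0$.

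Fields with $[f]_b<\infty$ are dense for $\|\cdot\|_2$, and we can subtract $\rho^{-1}\mu(f)\ind$ from them. Since $P$ contracts $\|\cdot\|_1$, it follows that
\begin{equation}\label{e:exact}
\|P^nf\|_1\to|\mu(f)|\quad\text{uniformly for $f$ in any $\|\cdot\|_2$-compact set.}
\end{equation}

\emph{Step 3: the rate.} For $r\leq u$, the field $g_{u+r}$ differs from $P^rE_rg_u$ by at most $Cr^{-\beta}\alpha_u$ in $\|\cdot\|_1$. In particular $|\mu(P^rE_rg_u)|\leq Cr^{-\beta}\alpha_u$. Moreover, $P^rE_rg_u$ lies in $\alpha_u$ times a compact set which depends only on $r$. By \eqref{e:exact}, for every $\eps'>0$ there is thus an $n$ such that $\|g_{u+n}\|_1\leq\eps'\alpha_u$ for all $u\geq n$.

Insert this in \eqref{e:DF}, with $\eps=2^{-q-2}$ and $\eps'=\eps/C_\eps$. For large $t$ we obtain $\alpha_t\leq2^{-q-1}\alpha_t^*+Ct^{-q}$. By induction, $t^q\alpha_t$ is bounded.

\emph{Step 4: conclusion.} Apply the above to a multiple of the regular field $P\ind-\ind$. It shows that $P^t\ind$ converges faster than any power to a field $h\geq0$, with $Ph=h$ and $\mu(h)=\rho$. This field is regular by Lemma~\ref{l:local}(a), and it is a function of $\eta_0$ by (A1). For general $g$, apply Steps 1--3 to a multiple of $g-\rho^{-1}\mu(g)h$.
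\end{proof}

\subsection{Coalescence of lineages}\label{s:pairs}

This subsection uses Section~\ref{s:mart}, Lemma~\ref{l:a} and the elementary properties \eqref{e:green} and \eqref{e:gbounds} of $G_L$. For a function of pairs, let
\[
P_2F(i,i')=\IE\Big[\sum_{\pi j=i,\ \pi j'=i'}F(j,j')\,\Big|\,\cF_0\Big].
\]
As in \eqref{e:mt},
\begin{equation}\label{e:mt2}
\mu_2(Z_{s+1}F)=\mu_2(Z_s\,P_2F),\qquad0\leq s\leq\infty.
\end{equation}
Since $P_2(hh')=hh'+c$, we have
\begin{equation}\label{e:second}
\mu_2(Z_{s+1}hh')-\mu_2(Z_shh')=\mu_2(Z_sc)\to\mu_2(Z_\infty c).
\end{equation}

\begin{lemma}\label{l:psd}
Let $Z$ be the indicator of an $\cF_0$-measurable equivalence relation on generation $0$ which commutes with spatial shifts. Then $\mu_2(Zc)\geq0$. If $\mu_2(Zc)=0$, then a.s.\ $\sum_{i'\in S}c(i,i')=0$ for every individual $i$ and every class $S$.
\end{lemma}

\begin{proof}
Regard $c$ as a positive semidefinite bilinear form. Let $\Lambda$ be a growing cube and fix $r$. For a class $S$, let $e_S$ be the indicator of its members in $\Lambda$. Let $t_S(i)$ be the sign of $\sum_{i'\in S}c(i,i')$ if $i$ lies in $\Lambda$ and within distance $r$ of $S$, and zero otherwise. By stationarity and Lemma~\ref{l:local}(b),
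\[
\IE\sum_Sc(e_S,e_S)=|\Lambda|\mu_2(Zc)+o(|\Lambda|),\qquad\IE\sum_Sc(t_S,t_S)\leq C_r|\Lambda|,
\]
\[
\IE\sum_Sc(t_S,e_S)=|\Lambda|\,\IE\sum_{i:x(i)=0}\ \sum_{S:\operatorname{dist}(i,S)\leq r}\Big|\sum_{i'\in S}c(i,i')\Big|+o(|\Lambda|).
\]
The first relation gives $\mu_2(Zc)\geq0$. If equality holds, the Cauchy--Schwarz inequality shows that the expectation on the right of the last line is zero. Let $r\to\infty$.
\end{proof}

\begin{lemma}\label{l:related}
If $\mu_2(Z_\infty c)=0$, then a.s.\ any two individuals of a generation are related.
\end{lemma}

\begin{proof}
For $i$ in generation $0$, $H_s(i)=\sum_{\pi^sj=i}h(j)$ is a martingale in $s$. Put
\[
J_s(i,i')=\IE[H_s(i)H_s(i')\mid\cF_0],
\]
which is a function of $\eta_0$. By \eqref{e:mt2} and \eqref{e:second}, for each $k$,
\[
\mu_2\big((Z_k-Z_0)J_s\big)=\mu_2(Z_{s+k}hh')-\mu_2(Z_shh')\to0\quad\text{as }s\to\infty.
\]
Conditioning on $\eta_0$ and using \eqref{e:irr}, we see that $J_s(i,i')\to0$ in probability whenever $i\neq i'$. Pass to a subsequence along which this holds a.s.\ for all such pairs.

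Suppose that, with positive probability, there are unrelated $i,i'$ with $h(i)h(i')>0$. By (A4) we can fix $i$, $i'$ and $B$ so that, with positive probability, we have in addition $\eta_0(\omega')=\eta_0(\omega)$ and $i\sim i'$ under $\omega'$. We work on this event. Choose $k$ so that $B$ lies after generation $-k$. The two populations coincide up to generation $-k$. By (A1), they also coincide after generation $0$.

Take the $\sim$-class in generation $-k$ from which $i$ and $i'$ descend under $\omega'$. Let $S$ and $S'$ be its sets of descendants in generation $0$ under $\omega$ and $\omega'$, and put $u=1_S-1_{S'}$. Since $i$ and $i'$ are not both in $S$, the function $u$ is nonzero at one of them, say $i$.

The function $u$ has finite support. Indeed, by \eqref{e:agree} and the Borel--Cantelli lemma, $W\neq W'$ at only finitely many sites in generations $-k+1,\dots,0$. These sites have finitely many descendants in generation $0$, and all other lineages are unchanged.

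In each generation $n\geq0$, the descendants of $S$ form a $\sim$-class under $\omega$, if there are any. The same is true of $S'$ under $\omega'$. Apply Lemma~\ref{l:psd} under both noises and subtract. This gives
\[
\sum_{j'}u(\pi^nj')\,c(j,j')=0\quad\text{for every $j$ in generation $n$.}
\]
Condition on $\cF_0$ and on the resampled noise. The last identity says that the martingale $\sum_ju(j)H_s(j)$ is orthogonal to $H_s(i_0)$ for every $i_0$ in generation $0$. Hence
\[
\sum_ju(j)J_s(i_0,j)=h(i_0)\sum_ju(j)h(j)\qquad\text{for all }s.
\]
By ergodicity there is an $i_0$ outside the support of $u$ with $h(i_0)>0$. Letting $s\to\infty$ gives $\sum_ju(j)h(j)=0$. Taking $i_0=i$ then gives $J_s(i,i)\to0$. This is impossible, since $J_s(i,i)\geq h(i)^2>0$.

So in each generation all individuals with $h>0$ are related. Finally, by \eqref{e:mt} and Proposition~\ref{p:h},
\[
\mu\big(1\{h\circ\pi^s=0\}\big)=\mu\big(1\{h=0\}P^s\ind\big)\to0.
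\]
Thus any two individuals have ancestors with $h>0$ in some common generation, and so they are related.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:pairs}]
(a) By Lemma~\ref{l:psd} with $Z\equiv1$, it suffices to show that $\mu_2(c)=0$. Let $\bar h_n(x)$ be the total reproductive value at $(x,n)$. Let $m(x,y)$ be that of the individuals at $(y,1)$ whose parent is at $x$. By (A2) and Lemma~\ref{l:local}(b), the sum
\[
\sum_{y,x',y'}\Cov\big(m(0,y),m(x',y')\big)
\]
converges absolutely. Summing over $y$ and $y'$ first, and conditioning on $\cF_0$, shows that it equals $\mu_2(c)+\sum_x\Cov(\bar h_0(0),\bar h_0(x))$. Shifting $y$ to the origin, and summing over the parental sites first, shows that it equals $\sum_x\Cov(\bar h_1(0),\bar h_1(x))$. Stationarity gives $\mu_2(c)=0$.

(b) Take $\Phi(x,x')=G_L(x-x')$, which is admissible uniformly in $L$. By \eqref{e:mt2} with $s=\infty$, together with \eqref{e:tay2}, \eqref{e:pair} and \eqref{e:green},
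\[
0=\mu_2\big(Z_\infty hh'(\Gamma_L-\Gamma_1)\big)+G_L(0)\,\mu_2(Z_\infty c)+O(1).
\]
The first term is bounded in $L$, while $G_L(0)\to\infty$. Hence $\mu_2(Z_\infty c)=0$, and Lemma~\ref{l:related} applies.

(c) Suppose the claim is false. By Lemmas~\ref{l:psd} and~\ref{l:related}, $Z_s\uparrow1$. Take $\Phi(x,x')=G(x-x')$, where
\[
G(z)=(1+z\cdot a^{-1}z)^{-\alpha/2},\qquad\alpha=d-\tfrac52.
\]
This is admissible. Since $0<\alpha<d-2$, we have $a\cdot\nabla^2G\leq-C^{-1}(1+|z|)^{1/2-d}$. Therefore
\[
\mu_2(Z_{s+1}F_\Phi)-\mu_2(Z_sF_\Phi)\leq C-C^{-1}\mu_2\big(Z_shh'(1+|z|)^{1/2-d}\big).
\]
The right hand side tends to $-\infty$ by monotone convergence, because $\IE[\bar h_0(0)\bar h_0(z)]\to\rho^2$ as $|z|\to\infty$. So $\mu_2(Z_sF_\Phi)/s\to-\infty$.

On the other hand, $|F_\Phi|\leq Cff'$ for the regular field $f=h+|\chi|+|\psi|$. We obtain a contradiction by showing that $\mu_2(Z_sff')=O(s)$. Let $k=\lceil s^\eps\rceil$. By \eqref{e:mt2},
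\[
\mu_2(Z_sff')=\mu_2\big(Z_{s-k}P_2^k(ff')\big).
\]
Now $P_2^k(ff')(i,i')$ is $P^kf(i)P^kf(i')$ plus a conditional covariance. By Lemma~\ref{l:local}(b), the covariance contributes at most a fixed power of $k$, which is $O(s)$ for small $\eps$. By Proposition~\ref{p:h} and \eqref{e:cone}, replacing $P^kf$ by $\rho^{-1}\mu(f)h$ costs $O(s^{2d}k^{-q})$ for every $q$. What remains is a multiple of $\mu_2(Z_{s-k}hh')$, which is $O(s)$ by \eqref{e:second}.
\end{proof}

\section{Showing convergence}\label{s:conv}

\subsection{Proof of Theorem~\ref{t:sbm}}

For bounded continuous $\phi$, the mean of $\langle X^N_0,\phi\rangle$ tends to $\langle X_0,\phi\rangle$. Its variance is $O(1/K)$ by Lemma~\ref{l:local}(b). So $X^N_0\to X_0$ in probability.

By \eqref{e:mp}, \eqref{e:qv}, Lemma~\ref{l:tight} and Proposition~\ref{p:reb}, every limit point of $X^N$ solves the martingale problem of Definition~\ref{d:sbm} on $\overline{\IR^d}$, with $\infty$ a trap for the spatial motion. The test functions are the constants plus $C_c^\infty(\IR^d)$, which form a core. This problem is well posed \citep[Section II.5]{P02}. Its solution is superBrownian motion started from $X_0$, which never charges $\infty$. Since $\cM_F(\IR^d)$ carries the relative topology, the convergence holds in $D([0,\infty),\cM_F(\IR^d))$. The parameters are nondegenerate by Lemma~\ref{l:a} and Proposition~\ref{p:pairs}(c).\qed

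\subsection{Proof of Theorem~\ref{t:single}}

\emph{Step 1: large families.} Choose $r_N$ with $K^{1/d}\ll r_N\ll\sqrt N$. Let $p_N$ be constant on the ball of radius $r_N$ and zero elsewhere, with $\rho\sum_xp_N(x)=K$. Then $\max p_N\to0$ and $X_0=\delta_0$. Let $g$ be $\ind$ or $h$, and let $\phi\geq0$ be bounded and Lipschitz. For $i$ in generation $0$ put
\[
T_N(i)=\frac1K\sum_{\pi^Nj=i}g(j)\phi_N(j),\qquad\Sigma_N=\sum_ip_N(x(i))\big(1-e^{-T_N(i)}\big).
\]
Apply Theorem~\ref{t:sbm} and Lemma~\ref{l:rep} with $\lambda p_N$ in place of $p_N$, and average over the initial types. For every $\lambda>0$ we get
\[
\IE\prod_i\Big(1-\lambda p_N(x(i))\big(1-e^{-T_N(i)}\big)\Big)\to e^{-\lambda V(\phi)}.
\]
The product is $\exp(-\lambda(1+O(\max p_N))\Sigma_N)$. Hence $\Sigma_N\to V(\phi)$ in probability.

For $\lambda=1$, the variables $K^{-1}\xi_N(g)$ are nonnegative, have mean one, and converge in law to a variable of mean one. They are therefore uniformly integrable. So is $\Sigma_N$, which is at most $\|\phi\|_\infty\IE[K^{-1}\xi_N(g)\mid\omega]$. Thus $\IE\Sigma_N\to V(\phi)$. Moving each $i$ to the origin changes $\IE\Sigma_N$ by $O(r_N/\sqrt N)$. We conclude that
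\begin{equation}\label{e:laplace}
K\,\IE^*\big[1-e^{-T_N(i)}\big]\to V(\phi).
\end{equation}

Take $g=h$ and $\phi$ constant, and differentiate with respect to the constant. This is legitimate because both sides are concave in it. We find that the size-biased law of $H_N(i)/K$ converges weakly to $u(2/\gamma)^2e^{-2u/\gamma}\,du$. Hence, for each $\lambda>0$,
\begin{equation}\label{e:cap}
K_n\IE^*\big[1\wedge(\lambda H_n(i)/K_n)\big]\to\int_0^\infty(1\wedge\lambda u)(2/\gamma)^2e^{-2u/\gamma}\,du<\frac2\gamma.
\end{equation}
Letting $\lambda\to\infty$ gives $\liminf K_n\theta_n\geq2/\gamma$.

\emph{Step 2: small families die out.} Let $\sigma_m(i)$ be the probability, given $\cF_0$, that $i$ has descendants in generation $m$. Then $\mu(\sigma_m)=\rho\theta_m$. Consider the resampling used for Lemma~\ref{l:smooth}(c), with $s=m$. It changes the survival indicators at the origin by at most $2\sum_yI_y1_{\Omega_y}$ in total. By H\"older's inequality,
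\[
\IE[I_y^21_{\Omega_y}]^{1/2}\leq\IE[I_y^4]^{1/4}\,\IP[\Omega_y]^{1/4},
\]
and so $[\sigma_m]_b\leq C_bm^\kappa$ for every $b$. A union bound and Proposition~\ref{p:h} now give
\[
\sigma_{2m}\leq P^m\sigma_m,\qquad\|P^m\sigma_m-\theta_mh\|_1=O(m^{-2}).
\]
Condition on $\cF_n$, take a union bound over the descendants in generation $n$, and use \eqref{e:mt} for the error. This yields
\begin{equation}\label{e:repel}
\theta_{n+2m}\leq\IE^*\big[1\wedge\theta_mH_n(i)\big]+O(m^{-2}).
\end{equation}

Put $x_n=K_n\theta_n$ and $\lambda=18/\gamma$, and note that $K_{3n}\leq3K_n$. If $x_n<\lambda$, then $x_{3n}\leq3\lambda$. If $x_n\geq\lambda$, then
\[
1\wedge\theta_nH_n\leq\frac{x_n}\lambda\big(1\wedge(\lambda H_n/K_n)\big).
\]
In this case \eqref{e:cap} and \eqref{e:repel} with $m=n$ give, for large $n$,
\[
x_{3n}\leq3\cdot\frac{x_n}\lambda\cdot\frac3\gamma+1=\frac{x_n}2+1.
\]
So $x_n$ is bounded along the powers of three. Since $\theta_n$ decreases, the whole sequence is bounded.

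Finally, take $m=\lfloor\eps N\rfloor$ and $n=N-2m$. By the bound just proved, $\theta_m\leq\lambda_\eps/K_n$ for a constant $\lambda_\eps$. Then \eqref{e:cap} and \eqref{e:repel} give
\[
\limsup_{N\to\infty}K_N\theta_N\leq\frac2{\gamma(1-2\eps)}.
\]
Hence $K_N\theta_N\to2/\gamma$. Dividing \eqref{e:laplace}, with $g=\ind$, by $K_N\theta_N$ shows that the conditional Laplace functionals converge to those of $\frac\gamma2\cN$.\qed

\section{Verification of Example~\ref{x:main}}\label{s:ex}

\subsection{Logistic branching random walk}

Let $f(y;\eta)=\eta(y)(m-\sum_z\lambda_z\eta(y+z))^+$, which is at most $f_*=m^2/(4\lambda_0)$. The noise at $(x,n)$ contains independent Poisson processes $U^{y}$ of rates $p(x-y)$. The number of children sent from $y$ to $x$ is $U^y(f(y;\eta_{n-1}))$. Further uniform variables at $(x,n)$ order the children at random and choose the parent of each uniformly at its site of origin. Condition (A1) is clear. For (A2), take $R$ to be the larger of the range of $p$ and $\sum_yU^y(f_*)$.

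\emph{Loss of memory.} We use the block construction of \citet[Section 3.1, Lemma 3.5 and Proposition 4.7]{BCD16}, which is restated in \citet[Section 2.3]{BDS24a}. Given $\eps>0$, for sufficiently small competition it provides a temporal scale $L_t$ and a spatial scale $L_s$ exceeding the interaction range. The block with index $(w,k)$ is
\[
\{(x,t):|x-L_sw|_\infty\leq L_s,\ kL_t<t\leq(k+1)L_t\}.
\]
Its base is the box of radius $2L_s$ around $L_sw$ at time $kL_t$. There are notions of good noise for a block, and of a good configuration on a base, with the following properties.
\begin{enumerate}
\item The blocks with good noise contain the open sites of an i.i.d.\ site percolation of density at least $1-\eps$. Call a block \emph{wet} if it starts an infinite backward open path whose spatial steps have sup-norm at most one, and \emph{dry} otherwise.
\item Suppose that block $(w,k)$ has good noise and that two solutions are good on its base. Then they are good and equal on the bases of the blocks $(w',k+1)$ with $|w'-w|_\infty\leq1$. If they are also equal on its base, they are equal throughout the block.
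\item The stationary solution is good on the base of every wet block. There is a deterministic configuration which is good on every base.
\end{enumerate}

Start a solution $\eta'$ from that configuration at time $-kL_t$. Then $\eta'_0(0)$ depends only on the noise within distance $Ck$. By the properties above, $\eta=\eta'$ throughout every wet block above level $-k$. A disagreement at $(0,0)$ can be traced back through neighbouring disagreements to time $-kL_t$. It therefore forces a path of dry blocks, adjacent in sup-norm, from the block $(0,-1)$ to level $-k+1$.

For a dry block $u$, let $r(u)$ be the least $r$ such that no backward open path from $u$ has $r$ sites. The event $\{r(u)=r\}$ depends only on the sup-norm ball of radius $r$ around $u$. Its probability is at most $\eps_1^r$, where $\eps_1\to0$ as $\eps\to0$ \citep[Section 2.2]{BCD16}.

Vitali's covering lemma gives disjoint balls of this kind whose triples cover the dry path. From these we extract a chain, with radii $r_1,\dots,r_n$, whose triples successively touch and join the two ends. Thus $\sum_jr_j\geq(k-2)/7$. Given the radii, there are at most $\prod_j(Cr_j)^{2d}$ choices of centres, with $C$ depending only on $d$. By independence, each choice has probability at most $\prod_j\eps_1^{r_j}$. For small $\eps$, the sum over all chains is exponentially small in $k$.

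So $\IP[\eta_0(0)\neq\eta_0'(0)]$ decays exponentially. This shows that $\eta_0$ is a function of the past noise, and it proves (A3).

\emph{Irreducibility.} Call a site \emph{fertile} if $f>0$ there. By ergodicity, the origin is fertile at arbitrarily remote times $-n$. For large $n$ there are paths of $n$ steps of $p$ from $(0,-n)$ to $(x(i),0)$ and to $(x(i'),0)$. We may take them to coincide until their last meeting. Let $\Lambda$ be a box containing all sites within twice the competition range of these paths.

Define a history $\eta'$ which equals $\eta$ outside $\Lambda\times(-n,0)$. Inside that set, put exactly one individual on each site that is occupied in $\eta$ or lies on a path, and none elsewhere.

The sites on the paths, and those fertile in $\eta$, are fertile in $\eta'$. Indeed, if the competition neighbourhood of such a site lies in $\Lambda$, the competition there is at most $\sum_z\lambda_z<m$. Otherwise the neighbourhood misses the paths, and $\eta'\leq\eta$ on it. So every site occupied in $\eta'$ has a fertile site one step of $p$ away in the previous generation.

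Let $B=\Lambda'\times(-n,0]$, where $\Lambda'$ is $\Lambda$ enlarged by the interaction range. With positive probability, the resampled noise produces $\eta'$ on $B$ and leads the lineages of $i$ and $i'$ along the paths to the same individual. Sites outside $B$ receive the same inputs as before. This proves (A4).

\subsection{The contact process}

Use the graphical representation. Let $\omega(x,n)$ consist of the death marks at $x$ and the arrows into $x$ during $(n-1,n]$. A space-time point is occupied if the dual process started there survives forever. Condition (A1) is clear. Let $R(x,n)$ be one plus the greatest distance reached from $(x,n)$ by following arrows backwards for one unit of time. It has exponential tails, which gives (A2).

The list $W(0,0)$ is determined by $\eta_{-1}$ and the marks in $(-1,0]$, both restricted to distance $R(0,0)$ from the origin. In the supercritical phase, the extinction time $\tau$ of the dual is such that $\IP[t<\tau<\infty]$ decays exponentially \citep[Part I, Theorem 2.30]{L99}. Also, the dual spreads at most linearly, up to exponentially small probabilities. So $\eta_{-1}(y)$ can be replaced by the indicator that the dual survives for time $\eps k$ within distance $k/2$ of $y$, with an error exponentially small in $k$. This proves (A3).

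For (A4), take a cube $\Lambda$ containing $x(i)$ and $x(i')$, and let $B=\Lambda\times\{0\}$. For some $\eps>0$, no mark involves $\Lambda$ or its neighbours during $(-\eps,0]$. With positive probability, the resampled marks before time $-\eps$ reproduce the old ones so closely that the order of all marks involving these sites is unchanged, and those after time $-\eps$ form the following sequence:
\begin{enumerate}
\item deaths at all sites of $\Lambda$ other than $x(i)$;
\item arrows spreading from $x(i)$ along a spanning tree of $\Lambda$;
\item deaths at the sites of $\Lambda$ which are vacant in $\eta_0$.
\end{enumerate}
Then $\eta_0$ is unchanged, and $i$ and $i'$ have the same parent.

\end{document}
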